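\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Proposition,sibling=thm]{prop}
\declaretheorem[name=Lemma,sibling=thm]{lem}
\declaretheorem[name=Corollary,sibling=thm]{cor}
\declaretheorem[name=Definition,sibling=thm,style=definition]{defn}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgb}{\overline{\mathcal{M}}_g}
\newcommand{\Mgnb}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Proj}{\operatorname{Proj}}

\title{On the birational models of $\overline{\mathcal{M}}_{g}$}
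\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $g\geq 111$ the moduli space $\mathcal{M}_g$ has infinitely many pairwise non-isomorphic projective compactifications that agree with $\overline{\mathcal{M}}_g$ in codimension one. They are obtained by flipping loci built from strata of meromorphic differentials in genus one. The same method gives infinitely many birational contractions of $\overline{\mathcal{M}}_{g,n}$ for all $g\geq 3$ and $n\geq 2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Deligne--Mumford space $\Mgb$ is one of many compactifications of the moduli space of curves. New ones can always be made by blowing up the boundary, so the interesting ones are those with no new divisors. These are the \emph{birational contractions} of $\Mgb$, the birational maps to normal projective varieties whose inverses contract no divisor. Each comes from the section ring of an effective divisor, and finding them is a principal reason to study the effective cone.

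Two systematic sources of compactifications are surveyed in~\cite{FS}. The Hassett--Keel program studies the log canonical models of $\Mgb$ for boundaries supported on the locus of singular curves, and its first steps were carried out in~\cite{HH1,HH2}. The stable modular compactifications were classified by Smyth~\cite{Smyth}, and are finite in number for each $g$. A Mori dream space has only finitely many birational contractions altogether~\cite{HuKeel}. The question of which varieties have finitely many log canonical models, as the boundary varies freely, is studied in~\cite{LiLi}.

In the presence of marked points several finiteness properties are known to fail. Keel~\cite{Keel} found nef divisors on $\Mgnb$ that are not semiample for $g\geq3$ and $n\geq1$. Strata of differentials give infinitely many extremal divisors for $g=1$ and $n\geq3$ by Chen and Coskun~\cite{ChenCoskun}, and for $g\geq 2$ and $n\geq g+1$ by Mullane~\cite{Mullane}. The pseudo-effective cone is not polyhedral for $g\geq2$ and $n\geq2$~\cite{Mullane2}, nor for $g=0$ and $n\geq 7$~\cite{CLTU,Mullane3,Braun}. These results say nothing about $n=0$. Moreover, neither a non-polyhedral cone nor a non-semiample divisor produces a projective model by itself.

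We construct infinitely many such models in the unpointed case. A \emph{small $\QQ$-factorial modification} is a birational contraction to a $\QQ$-factorial variety that is an isomorphism in codimension one.

\begin{restatable}{thm}{mainthm}\label{thm:main}
For every $g\geq 111$ there are infinitely many small $\QQ$-factorial modifications $\Mgb\dashrightarrow X_d$ such that the projective varieties $X_d$ are pairwise non-isomorphic. Each is an isomorphism on $\Mg$, and each is a log canonical model
\begin{equation*}
X_d=\Proj\bigoplus_{r\geq0}H^0\bigl(\Mgb,\lfloor r(K_{\Mgb}+\Theta_d)\rfloor\bigr)
\end{equation*}
of a Kawamata log terminal pair $(\Mgb,\Theta_d)$.
\end{restatable}

The argument also applies to pointed curves, where it covers all but finitely many $(g,n)$ with $g\geq3$. We identify two contractions if they differ by an isomorphism of their targets.

\begin{restatable}{thm}{pointedthm}\label{thm:pointed}
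Let $g\geq3$ and $n\geq2$, or let $g\geq111$ and $n\geq0$. Then $\Mgnb$ has infinitely many birational contractions to $\QQ$-factorial projective varieties.
\end{restatable}

The starting point is the sequence of Chen--Coskun divisors in $\Mb_{1,3}$, together with the covering curves used in~\cite{ChenCoskun} and generalised in~\cite{Mullane}. Attaching three tails places these divisors inside a boundary stratum $\Sigma$ of $\Mgb$, where they have codimension four in the ambient space. Let $\Delta$ be the sum of the three boundary divisors containing $\Sigma$. The key observation is that $K_{\Mgb}+\Delta$ has degree zero on all of the covering curves at once. So an arbitrarily small perturbation of $\Delta$ can make the log canonical class negative on a chosen one, and the minimal model program will then flip it.

The difficulty is to keep the perturbed pair log canonical, because the components of $\Delta$ meet each other and themselves in many strata besides $\Sigma$. In \S\ref{sec:torelli} we reduce this to finding one divisor class with suitable positivity on certain fibres of the Torelli map. We write such a class down in \S\ref{sec:adapted}, and construct the models in \S\ref{sec:models}. All of them map to the Satake compactification, which has the following consequence for the effective cone.

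\begin{restatable}{cor}{chambers}\label{cor:chambers}
For $g\geq111$ the cone $\Eff(\Mgb)$ contains infinitely many Mori chambers of full dimension, all of which contain the Hodge class $\lambda$ in their closure. In particular $\Mgb$ is not a Mori dream space.
\end{restatable}

The bound $111$ comes from the choices in \S\ref{sec:torelli} and \S\ref{sec:adapted}, and we do not expect it to be sharp. Since $\lambda$ is big, these results concern the interior of $\Eff(\Mgb)$. They do not decide whether that cone is polyhedral.

\section{Preliminaries}

We work over $\CC$, and divisor classes have rational coefficients.

\subsection{Strata of differentials in genus one}\label{sec:genusone}

Fix a smooth curve $E$ of genus one and let $F$ be the fibre over $E$ of the forgetful map of stacks $\Mb_{1,3}\to\Mb_{1,1}$. In the coordinates $u=x_1-x_3$ and $v=x_2-x_3$, the surface $F$ is the blow-up of $E\times E$ at the origin. The exceptional curve is $\delta_{123}$. The strict transform of $\{x_i=x_j\}$ is $\delta_{ij}$, and its total transform is $D_{ij}=\delta_{ij}+\delta_{123}$. For $\{i,j,k\}=\{1,2,3\}$ we have
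\begin{equation}\label{eq:psiF}
\psi_i\equiv\delta_{ij}+\delta_{ik}+\delta_{123}.
\end{equation}

For an integer $d\geq2$ let $R_d\subset F$ be the strict transform of the elliptic curve $\{v=du\}$. It is the closure of the locus
\begin{equation*}
dx_1-x_2-(d-1)x_3\sim K_E .
\end{equation*}
As $E$ varies, these curves cover the stratum of signature $(d,-1,1-d)$, which is one of the extremal divisors of~\cite{ChenCoskun}. The total transform $T_d=R_d+\delta_{123}$ is a fibre of the map $du-v\colon F\to E$. The identity $(du-v)^2=d(u-v)^2+d(d-1)u^2-(d-1)v^2$ and the theorem of the cube give
\begin{equation}\label{eq:Td}
T_d\equiv dD_{12}+d(d-1)D_{13}-(d-1)D_{23}.
\end{equation}

\begin{lem}\label{lem:surface}
The class $2T_d+\delta_{13}$ is nef and big on $F$, and $R_d$ is the only irreducible curve on which it has degree zero.
\end{lem}

\begin{proof}
The class is that of the effective divisor $2R_d+2\delta_{123}+\delta_{13}$. Since $R_d$ and $\delta_{13}$ are disjoint, its degrees on $R_d$, $\delta_{123}$ and $\delta_{13}$ are $0$, $1$ and $1$. Hence its square is $3$. Any other irreducible curve either has positive intersection with $T_d$ or is a fibre of $du-v$, and such a fibre meets $\delta_{13}$.
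\end{proof}

\subsection{Divisor theory on $\Mgnb$}\label{sec:divisors}

Let $g\geq3$ and $g+n\geq4$, and let $X=\Mgnb$ be the coarse moduli space. It is $\QQ$-factorial with quotient singularities. We write $\Delta_0$ and $\Delta_{i:S}$ for the boundary divisors, $\delta_0$ and $\delta_{i:S}$ for their classes on the stack, and $\delta$ for the sum of these classes. When $n=0$ we write $\delta_i=\delta_{g-i}$. By~\cite{HarrisMumford,Logan} the map from the stack to $X$ is ramified in codimension one only along $\Delta_{1:\emptyset}$, and
\begin{equation}\label{eq:K}
K_X=13\lambda+\sum_{i=1}^n\psi_i-2\delta-\delta_{1:\emptyset}.
\end{equation}

Let $\Delta$ be a sum of distinct boundary divisors other than $\Delta_{1:\emptyset}$. By a \emph{stratum of $\Delta$} we mean the closure of the locus of curves with a fixed dual graph, all of whose nodes have a type that occurs in $\Delta$. We count $X$ itself as a stratum. The boundary of the stack has normal crossings, so $(X,\Delta+\frac12\Delta_{1:\emptyset})$ is log canonical and its log canonical centres are strata of $\Delta$. The same therefore holds for $(X,\Delta)$.

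The Torelli map extends to a morphism from $X$ to the Satake compactification of $\mathcal A_g$. We denote it by $\tau\colon X\to Y$, where $Y$ is its image. The class $\lambda$ is the pullback of an ample class on $Y$.

An \emph{F-curve} in $\Mb_{0,k}$ is a one-dimensional boundary stratum. We will use the theorem of Keel and M\textsuperscript{c}Kernan~\cite{KeelMcKernan} that for $k\leq7$ every effective curve in $\Mb_{0,k}$ is numerically a non-negative combination of F-curves. This fails for large $k$~\cite{Ffalse}, and our choices are made so that $k\leq 7$ suffices. For the restriction of divisor classes to boundary strata and F-curves see~\cite{GKM}.

\subsection{The minimal model program}

We abbreviate Kawamata log terminal to klt. We need two results. The first is the basepoint-free theorem of Reid--Fukuda type.

\begin{thm}[\cite{Fujino}]\label{thm:bpf}
Let $(U,\Delta)$ be a log canonical pair, let $\tau\colon U\to Y'$ be a projective morphism, and let $B$ be a $\QQ$-Cartier divisor that is nef over $Y'$. Suppose that $B-(K_U+\Delta)$ is nef over $Y'$, and that it is big on $W$ over $\tau(W)$ whenever $W$ is $U$ or a log canonical centre. Then $B$ is semiample over $Y'$.
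\end{thm}

\begin{thm}[\cite{BCHM}]\label{thm:mmp}
Let $(X,\Theta)$ be a $\QQ$-factorial klt pair, projective over $Y$, with $\Theta$ and $K_X+\Theta$ big over $Y$. Then a $(K_X+\Theta)$-minimal model program over $Y$ with scaling of an ample divisor terminates. It ends with a $\QQ$-factorial variety, projective over $Y$, on which the transform of $K_X+\Theta$ is semiample over $Y$.
\end{thm}

The exceptional locus of each contraction in such a program is covered by contracted rational curves~\cite{Kawamata}.

\section{Curves contracted by the Torelli map}\label{sec:torelli}

\subsection{The stratum $\Sigma$}

We treat two cases together.

\smallskip
\emph{The unpointed case.} Let $X=\Mgb$ with $g\geq111$. Write
\begin{equation*}
g=3m+2p+5\quad\text{with }p\in\{7,8,9\}.
\end{equation*}
The bound on $g$ gives $m\geq2p+12$. Set
\begin{equation*}
m_1=m,\qquad m_2=m+p,\qquad m_3=m+p+4,\qquad \Delta=\Delta_{m_1}+\Delta_{m_2}+\Delta_{m_3}.
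\end{equation*}
Then $m_1+m_2+m_3=g-1$. Let $\Sigma$ be the stratum of $\Delta$ whose general curve is a genus one curve with three \emph{tails} attached, of genera $m_1$, $m_2$ and $m_3$.

\smallskip
\emph{The two-pointed case.} Let $X=\Mb_{g,2}$ with $g\geq3$, and let $\Sigma=\Delta=\Delta_{1:\{1,2\}}$. Here the three tails of the genus one component are the two marked points and the curve of genus $g-1$.

\smallskip
In both cases, fixing $E$ and the tails gives a map $\iota\colon F\to\Sigma$ whose image is contracted by $\tau$. The classes $\delta_{12},\delta_{13},\delta_{23},\delta_{123}$ are the pullbacks of four distinct boundary classes of $X$, none of which occurs in $\Delta$. In the unpointed case these are $\delta_{m_3+1},\delta_{m_2+1},\delta_{m_1+1},\delta_1$. In the two-pointed case they are $\delta_{0:\{1,2\}},\delta_{1:\{2\}},\delta_{1:\{1\}},\delta_{1:\emptyset}$. By~\eqref{eq:Td} there is therefore a class $L_d$ on $X$ with
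\begin{equation}\label{eq:Ld}
\iota^*L_d\equiv2T_d+\delta_{13}
\end{equation}
for every such $\iota$. By~\eqref{eq:K} and~\eqref{eq:psiF},
\begin{equation}\label{eq:trivial}
\iota^*(K_X+\Delta)\equiv\psi_1+\psi_2+\psi_3-2(\delta_{12}+\delta_{13}+\delta_{23})-3\delta_{123}\equiv0.
\end{equation}
Let $Z_d\subset\Sigma$ be the closure of the union of the curves $\iota(R_d)$. The three tails can be told apart, so the $Z_d$ for $d\geq2$ are distinct prime divisors of $\Sigma$.

\subsection{The open set $U$}

The positive genera of the components of a curve of compact type form a partition of $g$. Let $U\subset X$ be the locus of curves of compact type whose partition is a coarsening of
\begin{equation*}
\mu_1=(m,m,m,p,p,4,1)\qquad\text{or}\qquad\mu_2=(m,m,m-3,p,p,4,4)
\end{equation*}
in the unpointed case, and of $(g-1,1)$ in the two-pointed case. Smoothing nodes coarsens the partition, so $U$ is open. The partition lists the dimensions of the indecomposable factors of the polarised Jacobian, so $U=\tau^{-1}(Y')$ for an open set $Y'\subset Y$.

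\begin{lem}\label{lem:strata}
The general curve of every stratum of $\Delta$ lies in $U$ and has no rational component. In the unpointed case, if it has a component of genus one, then the rest of the curve has three connected components, of genera $m_1$, $m_2$ and $m_3$.
\end{lem}

\begin{proof}
In the two-pointed case the only strata are $X$ and $\Sigma$, because $g\geq 3$.

In the unpointed case each node cuts off a subcurve of genus $m_j<g/2$, and any two of these subcurves are nested or disjoint. Since $m_3<2m$, none of them contains two disjoint ones. So a maximal one is a chain, and its partition coarsens $(m)$, $(m,p)$ or $(m,p,4)$. Since $4m>g$ there are at most three maximal subcurves, and they are attached to a central component.

Suppose there are three. The amounts by which their genera exceed $m$ lie in $\{0,p,p+4\}$ and sum to at most $2p+5$. The possibilities are
\begin{equation*}
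(0,0,0),\quad(0,0,p),\quad(0,p,p),\quad(0,0,p+4),\quad(0,p,p+4),
\end{equation*}
with central genus $2p+5$, $p+5$, $5$, $p+1$ and $1$ respectively. In each case the partition coarsens $\mu_1$.

If there are two, both of genus $m_3$, then the central genus is $m-3$ and the partition coarsens $\mu_2$. In all remaining cases we may split tails of genus $m$ off the central component until there are three. So the partition coarsens $\mu_1$, and the central genus is larger than $m$.
\end{proof}

\subsection{Vertices}

Let $v$ be a vertex of the dual graph of a curve in $U$, of genus $h$ and with $k$ special points. Each special point determines a \emph{branch} at $v$, which is either a marked point or the subcurve attached there. If $h=0$ put $V_v=\Mb_{0,k}$. If $h\geq1$ let $V_v$ be a fibre over a smooth curve of the map of stacks $\Mb_{h,k}\to\Mb_h$, or of $\Mb_{1,k}\to\Mb_{1,1}$ when $h=1$. Gluing gives a finite map $\prod_vV_v\to U$. Every class $D$ on $X$ pulls back to a sum of classes $D_v$ from the factors, where
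\begin{equation}\label{eq:Dv}
D_v\equiv\sum_{j=1}^kb_j\psi_j-\sum_Sb_S\,\delta_S
\end{equation}
and $\delta_S=\delta_{0:S}$. For example, let $D=-\sum_{1\leq i\leq g/2} b(i)\delta_i$ on $\Mgb$ and put $b(g-i)=b(i)$. If the branches have genera $g_j$, then $b_j=b(g_j)$ and $b_S=b(\sum_{j\in S}g_j)$.

Let $Z\subset U$ be an irreducible curve contracted by $\tau$, and consider the dual graph at its general point. By the Torelli theorem, the components of positive genus have constant moduli along $Z$. So a finite cover of $Z$ lifts to some $\prod_vV_v$. Up to a positive factor,
\begin{equation}\label{eq:sum}
D\cdot Z=\sum_vD_v\cdot Z_v,
\end{equation}
where each $Z_v$ is zero or a positive multiple of an irreducible curve meeting the interior of $V_v$.

Now let $h\geq1$. For classes on $V_v$, write $x\succeq y$ if $x-y$ is numerically the sum of a nef class and an effective combination of the $\delta_S$. Let $D_{ij}=\sum_{S\supset\{i,j\}}\delta_S$ be the pullback of the diagonal. For $h\geq2$ let $f_j$ be the pullback of a point under the $j$th projection. Then $\psi_j\equiv(2h-2)f_j+\sum_{S\ni j}\delta_S$, with the first term omitted when $h=1$. Hence~\eqref{eq:Dv} becomes
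\begin{equation}\label{eq:defect}
D_v\equiv(2h-2)\sum_jb_jf_j+\sum_Se_S\,\delta_S,\qquad\text{where } e_S=\sum_{j\in S}b_j-b_S .
\end{equation}
For $i,j\in S$ we have $0\preceq\delta_S\preceq D_{ij}$. We also have
\begin{align}
D_{ij}&\preceq(h+1)(f_i+f_j)&&\text{if }h\geq2,\label{eq:bound2}\\
D_{ij}&\preceq2D_{is}+2D_{js}&&\text{if }h=1\text{ and }s\neq i,j.\label{eq:bound1}
\end{align}
Indeed, the differences are the pullbacks of a theta divisor under $x_i+x_j$ and $x_i+x_j-2x_s$ respectively.

Put $P_v=\sum_jf_j$ if $h\geq2$, and $P_v=\sum_{i<j}D_{ij}$ if $h=1$. This is the pullback of an ample class under a birational morphism that is an isomorphism on the interior of $V_v$. So any class $x\succeq P_v$ is big and has positive degree on every curve meeting the interior. The inequalities above show that for every class $D$ on $X$ there is a constant $c$ with
\begin{equation}\label{eq:dominate}
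D_v\succeq-cP_v
\end{equation}
for all vertices of positive genus. The constant does not depend on the smooth curve defining $V_v$, and there are only finitely many dual graphs.

Call a vertex of genus one \emph{special} if its branches have the genera and markings of the three tails, or of one tail and the union of the other two. In the first case $V_v=F$ and $D_v\equiv\iota^*D$. In the second, $V_v$ is a curve on which every $D$ has degree $\iota^*D\cdot\delta_{ij}$, where $i,j$ are the two tails that are united. Call an F-curve at a rational vertex \emph{special} if its four branches have the genera and markings of the three tails and of an unmarked curve of genus one. On it every $D$ has degree $\iota^*D\cdot\delta_{123}$.

\subsection{Effective divisors from adapted classes}

\begin{defn}\label{def:adapted}
A class $A$ on $X$ is \emph{adapted} if $\iota^*A\equiv0$ and there is an $\varepsilon>0$ such that the following hold at all vertices of all curves in $U$.
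\begin{enumerate}
\item If $v$ has positive genus and is not special, then $A_v\succeq\varepsilon P_v$.
\item If $v$ is rational, then $A_v$ is positive on every F-curve that is not special.
\end{enumerate}
\end{defn}

A rational vertex of a curve in $U$ has at most seven branches, so the theorem of Keel and M\textsuperscript{c}Kernan applies to it. By~\eqref{eq:sum}, an adapted class is therefore nef over $Y'$.

\begin{prop}\label{prop:G}
Suppose that an adapted class exists. Then for every $d\geq2$ there is an effective divisor $G_d$ on $X$ that contains no stratum of $\Delta$ and satisfies $G_d\cdot\iota_*R_d<0$.
\end{prop}

\begin{proof}
Let $A$ be adapted, and let $L$ be any class with $\iota^*L\equiv2T_d+\delta_{13}$. For $N\gg0$ the class $NA+L$ behaves as follows.
\begin{itemize}
\item At a non-special vertex of positive genus, $(NA+L)_v\succeq P_v$ by~\eqref{eq:dominate}.
\item At a special vertex with two branches it has positive degree, by Lemma~\ref{lem:surface}.
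\item At a special vertex with three branches it is nef and big, and it is trivial only on $R_d$.
\item At a rational vertex it is positive on every F-curve, hence on every curve. For the special F-curves this follows from Lemma~\ref{lem:surface}.
\end{itemize}
By~\eqref{eq:sum}, $NA+L$ is nef over $Y'$. Let $W$ be a stratum of $\Delta$. By Lemma~\ref{lem:strata} it meets $U$, and each component of a general fibre of $W\to\tau(W)$ is a finite image of a product $\prod_vV_v$. Our class is big on each factor, so it is big on $W$ over $\tau(W)$.

Suppose that $Z\subset U$ is contracted by $\tau$ and that $(NA+L)\cdot Z=0$. Then the only vertex that moves along $Z$ is a special vertex with three branches, and it moves along $R_d$. So every curve parametrised by $Z$ either has a node of a type not in $\Delta$, or has a genus one component whose three special points lie on $R_d$. The general curve of a stratum of $\Delta$ has neither property. Hence we can choose a point $w\in W\cap U$ on each stratum $W$ such that no curve $Z$ of this kind passes through $w$.

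By~\eqref{eq:Ld} and~\eqref{eq:trivial}, all of this applies both to $L=L_d$ and to $L=L_d-(K_X+\Delta)$. Theorem~\ref{thm:bpf} shows that $B=NA+L_d$ is semiample over $Y'$ for $N\gg0$. Let $\varphi\colon U\to U'$ be the morphism over $Y'$ that it defines, with $\varphi_*\OO_U=\OO_{U'}$. No contracted curve passes through any $w$, so $\varphi$ is an isomorphism near each $w$.

Let $H$ be an ample Cartier divisor on $X$. The class $B$ is the pullback of a class on $U'$ that is ample over $Y'$. Twisting $\varphi_*\OO_U(-H)$ by a high multiple of that class, we see that $\tau_*\OO_X(rB-H)$ generates $\OO_X(rB-H)$ at each $w$ when $r$ is large and divisible. After a further twist by an ample line bundle on $Y$, this direct image is globally generated. So for suitable $s$ a general member
\begin{equation*}
G_d\in|rB-H+s\lambda|
\end{equation*}
contains none of the finitely many points $w$. Finally, $B$ and $\lambda$ have degree zero on $\iota_*R_d$, so $G_d\cdot\iota_*R_d=-H\cdot\iota_*R_d<0$.
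\end{proof}

\section{Adapted divisor classes}\label{sec:adapted}

\begin{prop}\label{prop:two}
In the two-pointed case $K_X+\Delta$ is adapted.
\end{prop}

\begin{proof}
It is trivial on $F$ by~\eqref{eq:trivial}. On $U$ it equals
\begin{equation*}
13\lambda+\psi_1+\psi_2-2\delta_{0:\{1,2\}}-3\delta_{1:\emptyset}-2\delta_{1:\{1\}}-2\delta_{1:\{2\}}-\delta_{1:\{1,2\}}.
\end{equation*}
Every F-curve at a rational vertex is special, and so is every genus one vertex with at least two branches. At a vertex of genus at least two, the displayed coefficients give $b_j\geq1$ and $e_S\geq0$ in~\eqref{eq:defect}. So $(K_X+\Delta)_v\succeq P_v$.
\end{proof}

In the unpointed case define $A=-\sum_{1\leq i\leq g/2}b(i)\delta_i$, where
\begin{equation*}
b(i)=b(g-i)=\begin{cases}
3&\text{if }i\leq2p+8,\\
1&\text{if }i=m_j\text{ for some }j,\\
2&\text{if }i=m_j+1\text{ for some }j,\\
1.9&\text{if }i=g-2m_j\text{ for some }j,\\
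2.1&\text{for all other }i\leq g/2.
\end{cases}
\end{equation*}
The numbers $m_j$, $m_j+1$, $g-2m_j$ and $m_j-1$ differ from $m$ by
\begin{equation*}
0,\ p,\ p+4;\qquad1,\ p+1,\ p+5;\qquad2p+5,\ 5,\ -3;\qquad-1,\ p-1,\ p+3.
\end{equation*}
These twelve numbers are distinct because $p\geq7$. From $m\geq2p+12$ we get
\begin{equation}\label{eq:window}
2p+8<m-3\qquad\text{and}\qquad m+2p+8<g/2 .
\end{equation}
So $b$ is well defined, and
\begin{equation}\label{eq:values}
b(m_i+m_j)=2\ \text{ for }i\neq j,\qquad b(2m_j)=1.9,\qquad b(m_j-1)=2.1 .
\end{equation}

Let $U_0\subset U$ be the locus of curves of compact type whose partition coarsens $(m_1,m_2,m_3,1)$. It is the preimage of an open subset of $Y$, and it meets $\Sigma$. The only boundary divisors meeting $U_0$ are $\Delta_1$, the $\Delta_{m_j}$ and the $\Delta_{m_j+1}$. Comparing coefficients with~\eqref{eq:K} gives
\begin{equation}\label{eq:U0}
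K_X+\Delta=A+13\lambda\quad\text{on }U_0 .
\end{equation}

\begin{prop}\label{prop:zero}
In the unpointed case $A$ is adapted.
\end{prop}

\begin{proof}
We have $\iota^*A\equiv0$ by~\eqref{eq:U0} and~\eqref{eq:trivial}. Fix a curve in $U$, and distribute the seven parts of $\mu_1$ or $\mu_2$ among its components according to their genera. The \emph{weight} of a subcurve is the number of parts it receives from among the first three. Weights are additive and the whole curve has weight $3$. A subcurve of weight $0$ has genus at most $2p+8$, and one of weight $1$ has genus between $m-3$ and $m+2p+8$.

By the \emph{value} of a subcurve of genus $i$, with $0<i<g$, we mean $b(i)$. By~\eqref{eq:window}, a subcurve of weight $0$ or $3$ has value $3$. A subcurve of weight $1$ or $2$ has value $1$ or a value in $[1.9,2.1]$. In weight $1$ the value is $1$ exactly when the genus is some $m_j$, and in weight $2$ exactly when the genus is some $g-m_j$.

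\smallskip
\emph{Rational vertices.} On an F-curve whose branches have genera $g_1,\dots,g_4$ the degree of $A$ is
\begin{equation*}
b(g_1)+b(g_2)+b(g_3)+b(g_4)-b(g_1+g_2)-b(g_1+g_3)-b(g_2+g_3).
\end{equation*}
For weights $(3,0,0,0)$ this is $12-9>0$. For weights $(2,1,0,0)$ it is at least $8-3-4.2>0$. Suppose the weights are $(1,1,1,0)$. If one of $g_1,g_2,g_3$ is not an $m_j$, the degree is at least $6.9-6.3>0$. Otherwise the positive terms sum to $6$. By~\eqref{eq:values} the other three values sum to at most $6$, with equality only if $g_1,g_2,g_3$ are distinct. In that case the F-curve is special.

\smallskip
\emph{The coefficients $e_S$.} Now let $v$ have genus $h\geq1$. All values lie in $[1,3]$. So $e_S\geq0$ if $|S|\geq3$, and
\begin{equation}\label{eq:heavy}
e_S\geq|S|-1\quad\text{if $S$ contains a branch of value }3.
\end{equation}
Let $S$ be a pair of branches of weight $1$. If both have value $1$, then $e_S\geq0$ by~\eqref{eq:values}. Otherwise $e_S\geq2.9-2.1=0.8$. Hence $e_S$ can be negative only for a pair of branches of weights $1$ and $2$. There is at most one such pair. When it exists we label it $\{1,2\}$, and then
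\begin{equation*}
e_{12}=b(g_1)+b(g_2)-3\geq-1.
\end{equation*}
When it does not exist, the terms involving $D_{12}$ below are to be omitted.

\smallskip
\emph{Vertices of genus $h\geq2$.} Since $h$ is a sum of parts of $\mu_1$ or $\mu_2$, we have $h\geq4$. By~\eqref{eq:defect} and~\eqref{eq:bound2},
\begin{equation*}
A_v\succeq(2h-2)\sum_jf_j-D_{12}\succeq(h-3)\sum_jf_j\succeq P_v .
\end{equation*}

\smallskip
\emph{Vertices of genus one.} Here the partition is a coarsening of $\mu_1$, and $v$ receives the part $1$. We may assume that $v$ is not special and has at least two branches. By~\eqref{eq:bound1} it is enough to find a branch $s$ and an $\varepsilon>0$ with $A_v\succeq\varepsilon\sum_{j\neq s}D_{js}$.

First suppose that some branch $s$ has value $3$. If the pair $\{1,2\}$ exists, then $g-g_1-g_2$ is the sum of $1$ and some of the parts $p,p,4$. So it lies in $\{1,5,p+1,p+5,2p+1,2p+5\}$. If $b(g_1)=b(g_2)=1$, it would also be a difference $m_j-m_i$, and so lie in $\{4,p,p+4\}$. These two sets are disjoint. Hence $e_{12}\geq1+1.9-3=-0.1$. By~\eqref{eq:heavy} and~\eqref{eq:bound1},
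\begin{equation*}
A_v\succeq\sum_{j\neq s}D_{js}-0.1\,D_{12}\succeq0.8\sum_{j\neq s}D_{js}.
\end{equation*}

If no branch has value $3$, the weights of the branches are $(1,2)$ or $(1,1,1)$. For weights $(1,2)$ we have
\begin{equation*}
A_v\equiv\bigl(b(g_1)+b(g_1+1)-3\bigr)D_{12}.
\end{equation*}
As $v$ is not special, $g_1$ is not an $m_j$. If $g_1+1$ is an $m_j$, the coefficient is $0.1$ by~\eqref{eq:values}. If not, it is at least $0.8$.

For weights $(1,1,1)$ the three genera sum to $g-1$. By the list in the proof of Lemma~\ref{lem:strata}, three of the $m_j$ have this sum only if they are distinct. As $v$ is not special, some branch $s$ therefore has value at least $1.9$. Calling the other two branches $i$ and $j$, we have $e_{is},e_{js}\geq0.8$, $e_{ij}\geq0$ and $e_{ijs}\geq0.9$. So $A_v\succeq0.4\,(D_{is}+D_{js})$.
\end{proof}

\section{Covering curves and the birational models of $\Mgnb$}\label{sec:models}

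In~\cite{ChenCoskun,Mullane} a covering curve of negative degree shows that a divisor is extremal. Here it shows that a locus is modified by a minimal model program.

\begin{prop}\label{prop:criterion}
Let $X=\Mgnb$ and $\Delta$ be as in \S\ref{sec:divisors}. Let $\Sigma$ be a stratum of $\Delta$, and let $Z_d$ for $d\geq2$ be distinct prime divisors of $\Sigma$. Suppose the following.
\begin{enumerate}
\item There are an open set $Y_0\subset Y$ meeting $\tau(\Sigma)$ and an effective divisor $D$ not containing $\Sigma$ such that $K_X+\Delta-D$ is nef over $Y_0$.
\item For each $d$ there is an effective divisor $G_d$ containing no stratum of $\Delta$, and a dense subset of $Z_d$ is covered by numerically proportional irreducible curves $R$, contracted by $\tau$, with
\begin{equation*}
(K_X+\Delta)\cdot R=0\qquad\text{and}\qquad G_d\cdot R<0.
\end{equation*}
\end{enumerate}
Then for each $d$ there is a klt pair $(X,\Theta)$ with a $\QQ$-factorial minimal model $\phi_d\colon X\dashrightarrow X_d$ over $Y$, such that infinitely many of the birational contractions $\phi_d$ are distinct.
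\end{prop}

\begin{proof}
Fix $d$ and an ample divisor $H$. Since $G_d$ contains no log canonical centre, the pair $(X,\Delta+2\varepsilon G_d)$ is log canonical for a small rational $\varepsilon>0$. As $X$ is klt, the pair $(X,(1-\eta)\Delta+\varepsilon G_d)$ is klt for $0<\eta\leq\frac12$. Choose a rational $t>0$ with $(\varepsilon G_d+tH)\cdot R<0$. Then choose a rational $\eta$ in this range for which $tH+\eta\Delta$ is ample. For a general effective $H'\sim_\QQ tH+\eta\Delta$ with small coefficients, the divisor
\begin{equation*}
\Theta=(1-\eta)\Delta+\varepsilon G_d+H'
\end{equation*}
is big and $(X,\Theta)$ is klt. We have
\begin{equation*}
K_X+\Theta\sim_\QQ(K_X+\Delta-D+tH)+(D+\varepsilon G_d),\qquad(K_X+\Theta)\cdot R<0 .
\end{equation*}
The first summand is ample over $Y_0$. So $K_X+\Theta$ is big over $Y$, and its stable base locus over $Y$ is disjoint from
\begin{equation*}
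\Omega=\tau^{-1}(Y_0)\setminus\Supp(D+G_d).
\end{equation*}
Let $\phi_d$ be the result of the minimal model program of Theorem~\ref{thm:mmp}. Let $N_d\subset X$ be the closed set where $\phi_d$ is not a local isomorphism.

The steps of the program preserve the direct images on $Y$ of sufficiently divisible multiples of $K_X+\Theta$. Each step modifies only a union of curves of negative degree, and these lie in the stable base locus. By induction every step is an isomorphism on $\Omega$. Since $\Omega$ meets $\Sigma$, we have $\Sigma\not\subset N_d$.

On $X_d$ the transform of $K_X+\Theta$ is semiample over $Y$. So the stable base locus of $K_X+\Theta$ over $Y$ is contained in $N_d$. This base locus contains every curve $R$, and hence $Z_d\subset N_d$.

The set $N_d$ depends only on the contraction $\phi_d$. The proper closed subset $N_d\cap\Sigma$ of $\Sigma$ contains only finitely many prime divisors of $\Sigma$. So any one contraction equals $\phi_d$ for only finitely many $d$.
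\end{proof}

\pointedthm*

\begin{proof}
We first check the hypotheses of Proposition~\ref{prop:criterion} in the two cases of \S\ref{sec:torelli}. An adapted class exists by Propositions~\ref{prop:two} and~\ref{prop:zero}. So (2) holds for the curves $\iota(R_d)$, by~\eqref{eq:trivial} and Proposition~\ref{prop:G}. Adapted classes are nef over $Y'$, so (1) holds with $D=0$. In the two-pointed case we take $Y_0=Y'$, and in the unpointed case we take $Y_0=\tau(U_0)$ and use~\eqref{eq:U0}.

In both cases the general curve of $\Sigma$ has a component of genus at least two that stays fixed, with its special points, along the curves $R$. Choose one and call it $C$. We show that this property and the hypotheses pass from $X=\Mgnb$ to $X'=\Mb_{g,n+1}$.

Let $\pi\colon X'\to X$ forget the last point. Put $\Delta'=\pi^*\Delta$ and $G_d'=\pi^*G_d$. The divisor $\Delta'$ is reduced and does not contain $\Delta_{1:\emptyset}$. Every stratum of $\Delta'$ maps onto a stratum of $\Delta$, so $G_d'$ contains none of them. Let $\Sigma'$ and $Z_d'$ be obtained from $\Sigma$ and $Z_d$ by placing the new point on $C$. Lift each $R$ to a curve $R'$ by keeping the new point at a fixed general point of $C$. These curves cover a dense subset of $Z_d'$, and $G_d'\cdot R'<0$.

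Let $\omega$ be the pullback of the nef class $\psi$ on $\Mb_{g,1}$ under the map that remembers only the new point. Then $\psi_{n+1}=\omega+\sum_{S\ni n+1}\delta_{0:S}$, and~\eqref{eq:K} gives
\begin{equation*}
K_{X'}+\Delta'=\pi^*(K_X+\Delta)+\omega+D_1,\qquad D_1=\delta_{1:\{n+1\}}+\sum_{\substack{S\ni n+1\\|S|\geq3}}\delta_{0:S}.
\end{equation*}
The curve $R'$ is disjoint from $D_1$ and has $\omega\cdot R'=0$, which gives (2). Hypothesis (1) holds with $D'=\pi^*D+D_1$. The theorem follows by induction on $n$.
\end{proof}

\mainthm*

\begin{proof}
Let $\Theta$ and $\phi_d\colon X=\Mgb\dashrightarrow X_d$ be as in Proposition~\ref{prop:criterion}, whose hypotheses were checked above. The fibre of $\tau$ through a smooth curve is a single point, so $\phi_d$ is an isomorphism on $\Mg$.

We show that no boundary divisor is contracted. If $\Delta_i$ were contracted, then by~\cite{Kawamata} the general fibre of $\Delta_i\to\tau(\Delta_i)$ would be uniruled. For $i=0$ this fibre is birational to the symmetric square of a general curve of genus $g-1$. For $i=1$ it is birational to such a curve, and for $i\geq3$ to a product of general curves of genera $i$ and $g-i$. None of these is uniruled.

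For $i=2$ the hyperelliptic involution makes the fibre uniruled, so we argue differently. Over a general point of $\tau(\Delta_2)$ the fibre of $\tau$ is a finite image of a product $C\times C'$ of curves of genera $2$ and $g-2$. Every class on $X$ pulls back to a multiple of the ample class $K_{C\times C'}$, and $\delta_2$ pulls back to $-K_{C\times C'}$. Write $\Theta=\theta\Delta_2+\Theta'$, where $\Theta'$ is effective and does not contain $\Delta_2$. Then $\theta<1$, the class $K_X+\theta\Delta_2$ pulls back to $(2-\theta)K_{C\times C'}$, and $\Theta'$ pulls back to a non-negative multiple of $K_{C\times C'}$. So $K_X+\Theta$ is ample over a neighbourhood of this point of $Y$, and $\phi_d$ is an isomorphism there. Hence $\phi_d$ is a small $\QQ$-factorial modification.

Let $H_d$ be the strict transform on $X$ of an effective ample divisor on $X_d$. Put
\begin{equation*}
\Theta_d=\Theta+aH_d+\Lambda,
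\end{equation*}
where $a>0$ is small and rational, and $\Lambda\sim_\QQ M\lambda$ is general with small coefficients. Since $\lambda$ is semiample, $(X,\Theta_d)$ is klt. The transform of $K_X+\Theta+aH_d$ on $X_d$ is ample over $Y$, so the transform of $K_X+\Theta_d$ is ample for $M\gg0$. As $\phi_d$ is small, $X_d$ is the log canonical model of $(X,\Theta_d)$.

Finally, $\Mgb$ is of general type~\cite{HarrisMumford,EisenbudHarris}, so its group of birational automorphisms is finite~\cite{Matsumura}. Two contractions with isomorphic targets differ by an element of this group. Hence the infinitely many distinct $\phi_d$ have infinitely many non-isomorphic targets, and we keep one $d$ for each.
\end{proof}

\chambers*

\begin{proof}
The cones $\phi_d^*\operatorname{Amp}(X_d)$ are open in $N^1(\Mgb)_{\mathbb R}$, because the $\phi_d$ are small $\QQ$-factorial modifications. They are pairwise disjoint, because a rational class in the $d$th cone has a section ring whose $\Proj$ is $X_d$. Each $X_d$ maps to $Y$, so $\lambda$ is nef on $X_d$ and lies in the closure of each cone. A Mori dream space has only finitely many small $\QQ$-factorial modifications~\cite{HuKeel}.
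\end{proof}

\end{document}
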